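\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\nm}[1]{[\![#1]\!]}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Maxwell equations in arbitrary anisotropic media]{Strichartz estimates and the well-posedness threshold for Maxwell equations in arbitrary anisotropic media}
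\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Maxwell equations, Strichartz estimates, rough coefficients, variable multiplicity, conical refraction, norm inflation}
\subjclass[2020]{Primary: 35L45, 35B65, Secondary: 35Q61.}

\begin{abstract}
We prove Strichartz estimates for three-dimensional Maxwell equations whose permittivity and permeability are arbitrary positive definite matrices with one derivative in $L^1_tL^\infty_x$. Nothing is assumed about their eigenvalues or eigenvectors, and the loss of derivatives in $L^4_tL^\infty_x$ is sharp up to the endpoint. We deduce local well-posedness in $H^s$, $s>7/3$, for every material law given by strongly convex electric and magnetic energies, including the Kerr law. For an explicit biaxial crystal we prove norm inflation for $17/8<s<(5+\sqrt{185})/8=2.325\ldots$ This determines the threshold for general material laws to within $1/120$ of a derivative.
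\end{abstract}

\maketitle

\section{Introduction}

Electromagnetic waves in a three-dimensional medium are governed by
\begin{equation}\label{eq:Maxwell}
\partial_t\D=\nabla\times\HH-\J_e,\quad \partial_t\B=-\nabla\times\E-\J_m,\quad \nabla\cdot\D=\rho_e,\quad \nabla\cdot\B=\rho_m
\end{equation}
for $(t,x)\in\R\times\R^3$. We write $u=(\D,\B)$ and $\rho_{em}=(\rho_e,\rho_m)$, and call $u$ \emph{charge-free} if $\rho_{em}=0$. Let $\CC(\xi)$ be the symmetric matrix $(\E,\HH)\mapsto(-\xi\times\HH,\xi\times\E)$.

In a linear medium $\D=\varepsilon\E$ and $\B=\mu\HH$, with real symmetric \emph{permittivity} $\varepsilon(t,x)$ and \emph{permeability} $\mu(t,x)$. The evolution equations become $Pu=-(\J_e,\J_m)$, where
\[
Pu=\partial_tu+\CC(\partial)(Mu),\qquad M=\diag(\varepsilon^{-1},\mu^{-1}).
\]
Our only hypothesis, on a time interval $[0,T]$ with $T\le1$, is
\begin{equation}\label{eq:Hyp}
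\Lambda^{-1}\le M\le\Lambda,\qquad \|\partial_{t,x}M\|_{L^1_TL^\infty}\le\Lambda .
\end{equation}
In a nonlinear medium $(\E,\HH)=\nabla W(u)$. We call the law \emph{admissible} if $W(u)=W_e(\D)+W_m(\B)$ is smooth and $M(u)=\nabla^2W(u)$ is positive definite for all $u$. The Kerr law $\D=(1+|\E|^2)\E$, $\B=\HH$ is admissible, with $W_e$ the Legendre transform of $\frac12|\E|^2+\frac14|\E|^4$. The Cauchy problem is
\begin{equation}\label{eq:QL}
\partial_tu+\CC(\partial)\nabla W(u)=0,\qquad \rho_{em}=0,\qquad u(0)=u_0\in H^s(\R^3;\R^6).
\end{equation}

The energy method solves \eqref{eq:QL} for $s>5/2$ (cf.\ \cite{Kato}). For scalar quasilinear wave equations, Strichartz estimates lower this bound to $9/4$ (Bahouri--Chemin \cite{BC}) and to $13/6$ (Tataru \cite{Tataru}). The sharp bound is $2$ (Smith--Tataru \cite{ST05}, Lindblad \cite{Lindblad}). Schippa--Schnaubelt \cite{SS2d} carried Tataru's estimates over to Maxwell equations in two dimensions. In three dimensions the characteristic set has two sheets which touch, and the results depend on how they touch.

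Schippa \cite{Schippa} treated scalar coefficients and $\varepsilon=\diag(\varepsilon_1,\varepsilon_2,\varepsilon_2)$. He obtained well-posedness for $s>13/6$ for a simplified model of the Kerr system, and for $s>9/4$ for a law with a fixed optic axis. For the Kerr system itself the optic axis is the unknown $\E$, and it degenerates where $\E=0$.

For biaxial media Liess \cite{Liess} showed that waves decay only like $|t|^{-1/2}$, already for constant coefficients; see also \cite{MS}. Hence the natural exponents are
\begin{equation}\label{eq:Adm}
\frac2p+\frac1q\le\frac12,\qquad \rho=3\Big(\frac12-\frac1q\Big)-\frac1p .
\end{equation}
Schippa--Schnaubelt \cite{SSfull} proved these estimates with an additional loss of $\frac1{2p}+\delta$ derivatives for $C^1$ coefficients which are simultaneously diagonalizable and uniformly biaxial. They deduced well-posedness for $s>2+\frac7{18}$, for small data and diagonal laws with separated eigenvalues. They left open whether Tataru's loss $\frac1{3p}$ can be reached, and which regularity can be achieved for the quasilinear problem.

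We reach the loss $\frac1{3p}$ and remove all structural assumptions. The medium may pass freely between the isotropic, uniaxial and biaxial types.

\begin{theorem}[Strichartz estimates in arbitrary media]\label{thm:Str}
Assume \eqref{eq:Hyp} and \eqref{eq:Adm}, and let $S_\lambda$ denote the spatial Littlewood--Paley projections. For $\delta>0$ and $\lambda\ge1$,
\[
\|S_\lambda u\|_{L^p_TL^q}\lesssim_{\Lambda,\delta}\lambda^{\rho+\frac1{3p}+\delta}\big(\|u(0)\|_{L^2}+\|Pu\|_{L^1_TL^2}\big)+\lambda^{-1}\|S_\lambda\rho_{em}\|_{L^p_TL^q}.
\]
\end{theorem}

For $(p,q)=(4,\infty)$ the exponent is $\frac43+\delta$. It cannot be lowered, even if $L^4_T$ is weakened to $L^1_T$.

\begin{theorem}[Sharpness of the loss]\label{thm:Sharp}
There is a constant medium $M_0$ such that for no $\gamma<4/3$ does
\[
\|S_\lambda u\|_{L^1(0,1;L^\infty)}\lesssim\lambda^\gamma\big(\|u(0)\|_{L^2}+\|Pu\|_{L^1(0,1;L^2)}\big)
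\]
hold uniformly for charge-free $u$ and smooth $M$ in a $W^{1,\infty}$-neighbourhood of $M_0$.
\end{theorem}

Our main results concern the quasilinear problem.

\begin{theorem}[Local well-posedness for every admissible law]\label{thm:LWP}
Let $W$ be admissible, $s>7/3$ and $R>0$. There is $T>0$ such that for all charge-free $u_0$ with $\|u_0\|_{H^s}\le R$, problem \eqref{eq:QL} has a solution $u\in C([0,T];H^s)$ with $\nabla u\in L^4_TL^\infty$. It is unique in this class, and $u_0\mapsto u$ is continuous into $C([0,T];H^s)$.
\end{theorem}

\begin{theorem}[Norm inflation in a biaxial crystal]\label{thm:Ill}
Let $W$ be an admissible law which for small fields equals
\begin{equation}\label{eq:W}
\tfrac12(\D_1^2+\D_2^2+\B_1^2+\B_2^2)+\tfrac15(\D_3-\D_1)^2+\tfrac15(\B_3+\B_1)^2+\tfrac53\D_1^3+\D_1\D_2^2,
\end{equation}
and let $\frac{17}8<s<s_*:=\frac{5+\sqrt{185}}8$. For every $\tau>0$ there is a smooth solution of \eqref{eq:QL} on $[0,\tau]$ with $\|u(0)\|_{H^s}\le\tau$ and $\|u(\tau)\|_{H^s}\ge1/\tau$.
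\end{theorem}

Thus the threshold for the class of admissible laws lies in $[s_*,7/3]$, an interval of length less than $1/120$. It is larger than the threshold $2$ of scalar wave equations, and larger than the value $9/4$ suggested by the constant-coefficient estimates. We do not decide what happens for $s_*\le s\le7/3$. Particular laws can have a lower threshold, as in \cite{Schippa}, and we do not claim that $7/3$ is optimal for the Kerr law.

The proof of Theorem \ref{thm:Str} starts from the frequency truncation and the partition of time in \cite{BC,Tataru}. We construct no parametrix. Instead we observe that the decay $|t|^{-1/2}$ requires only the \emph{first} moment of each wave packet about its ray. An energy estimate controls this moment through mode conversion. To sum over packets we need a curvature bound that is uniform over all media, and we derive it from the classical duality between ray and normal surfaces.

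The counterexamples use Hamilton's circle, along which the group velocity is constant. As in the linear examples of Smith--Tataru \cite{ST02}, we trap a wave in a quadratic guide. Here the guide is a moving spot, and it has to keep a whole arc of directions in phase. For Theorem \ref{thm:Ill} the guide must itself be a small $H^s$ solution of \eqref{eq:QL}. This causes the gap between $s_*$ and $7/3$.

\medskip

\emph{Outline of the paper.} Section \ref{sec:Prelim} contains the symbol calculus and the geometry of the characteristic set. Theorem \ref{thm:Str} is proved in Section \ref{sec:Str} and Theorem \ref{thm:LWP} in Section \ref{sec:LWP}. In Section \ref{sec:Counter} we prove Theorems \ref{thm:Sharp} and \ref{thm:Ill}.

\section{Preliminaries}\label{sec:Prelim}

Throughout, $\|\cdot\|$ is the norm of $L^2(\R^3)$ and $D=-i\nabla$.

\subsection{Pseudo-differential operators}
For $0<h\le1$ let $\Sy$ be the class of matrix symbols with $|\partial^\alpha_{x,\xi}c|\le C_\alpha h^{-|\alpha|}$, and set $\Op(c)=c(x,h^2D)$. The statement $c\in\gamma\Sy$ means that the constants of $c/\gamma$ are uniform in all parameters. The dilation $x\mapsto hx$ turns $\Sy$ into $S^0_{0,0}$. The calculus of this class (cf.\ \cite{KG}) gives the following for $c,c'\in\Sy$.
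\begin{itemize}
\item $\Op(c)$ is bounded on $L^2$, and $[x,\Op(c)]=ih^2\Op(\nabla_\xi c)=O(h)$.
\item If $\partial_\xi c\in\gamma\Sy$ and $\partial_xc'\in\gamma'\Sy$, then $\Op(c)\Op(c')-\Op(cc')\in h^2\gamma\gamma'\Op(\Sy)$.
\item If $c$ is Hermitian and $\partial_x\partial_\xi c\in\gamma\Sy$, then $\Op(c)-\Op(c)^*=O(h^2\gamma)$.
\item If the supports of $c,c'$ are at distance $\gtrsim h^{1-\delta}$, then $\Op(c)\Op(c')=O(h^\infty)$.
\end{itemize}
Let $\partial_tz+ih^{-2}\Op(c)z=f$ on $[0,1]$, where $c(t)$ is Hermitian, $\partial_x\partial_\xi c\in\gamma(t)\Sy$ and $\int\gamma\lesssim1$. Then $\|z\|_{L^\infty L^2}\lesssim\|z(0)\|+\|f\|_{L^1L^2}$. Commuting with $X=x-tV$, $V\in\R^3$, we also get
\begin{equation}\label{eq:Moment}
\|Xz\|_{L^\infty L^2}\lesssim\|xz(0)\|+\|\Op(\nabla_\xi c-V)z\|_{L^1L^2}+\|Xf\|_{L^1L^2}.
\end{equation}

\subsection{The characteristic set of an arbitrary medium}
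Let $N=\diag(\varepsilon^{-1/2},\mu^{-1/2})$ be constant, $|\xi|\sim1$, and $A(N,\xi)=N\CC(\xi)N$. All constants in this subsection depend only on the ellipticity of $N$.

The nonzero blocks of $A$ are $K$ and $K^t$, where
\[
K=\mu^{-1/2}[\xi\times]\varepsilon^{-1/2}=[\zeta\times]\mu^{1/2}\varepsilon^{-1/2},\qquad\zeta=(\det\mu)^{-1/2}\mu^{1/2}\xi .
\]
Locally in $(N,\xi)$ choose a smooth orthonormal frame $F\in\R^{3\times2}$ of $\zeta^\perp$, and put $a=(F^tKK^tF)^{1/2}$. Complete the columns $O_\pm=2^{-1/2}(K^tFa^{-1},\pm F)$ by an orthonormal frame $O_0$ of $\ker A$. This gives a smooth orthogonal matrix $O=(O_+,O_-,O_0)$ with
\begin{equation}\label{eq:Block}
O^tAO=\diag(a,-a,0).
\end{equation}
Write $a=a_0+b$ with $a_0$ scalar and $b$ trace-free. The positive eigenvalues of $A$ are $\omega_1=a_0-|b|$ and $\omega_2=a_0+|b|$.

\begin{lemma}\label{lem:Axes}
There are lines $\ell,\ell'$ through the origin, depending on $N$, such that
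\[
|\nabla_\xi b|\lesssim\kappa|b|,\qquad\kappa(\xi):=\dist(\xi,\ell\cup\ell')^{-1}.
\]
Either $b\ne0$ off these lines, or $\omega_1=\omega_2$ is a constant multiple of $|\zeta|$.
\end{lemma}

\begin{proof}
Let $\gamma_0$ be the middle eigenvalue of $\mathcal G=\mu^{1/2}\varepsilon^{-1}\mu^{1/2}$. The form $\mathcal G-\gamma_0$ is a difference of two squares, so $\mathcal G=\gamma_0+p\otimes p'+p'\otimes p$ for some $p,p'\in\R^3$. We have $a^2=|\zeta|^2\tilde F^t\mathcal G\tilde F$, where $\tilde F=[\zeta\times]^tF/|\zeta|$ is another orthonormal frame of $\zeta^\perp$. Identify vectors in $\R^2$, and trace-free symmetric matrices through their first row, with complex numbers. The trace-free part of $a^2$ is then the product
\[
2a_0b=|\zeta|^2(\tilde F^tp)(\tilde F^tp'),\qquad\text{with }|\tilde F^tp|=|p\times\zeta|/|\zeta| .
\]
If $p,p'\neq0$, take $\ell=\{\zeta\parallel p\}$, $\ell'=\{\zeta\parallel p'\}$ and differentiate logarithmically. Otherwise $a^2=\gamma_0|\zeta|^2$, and any lines will do.
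\end{proof}

For a fixed biaxial medium the curvature was computed in \cite{Liess,MS}. To obtain a uniform bound we use the duality principle of crystal optics \cite{BW}.

\begin{lemma}\label{lem:Curv}
Off $\ell\cup\ell'$ we have $|\nabla^2_\xi\omega_j|\gtrsim1$ for $j=1,2$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:Axes} we may assume that $\omega=\omega_j$ is simple. Let $e(\xi)$ be a real unit eigenvector, $(\E,\HH)=Ne$ and $(\D,\B)=N^{-1}e$. Then $\omega\D=-\xi\times\HH$ and $\omega\B=\xi\times\E$. Hence $\D\cdot\HH=\B\cdot\E=0$ and $\D\cdot\E=\B\cdot\HH=\frac12$. The group velocity is $v=\nabla\omega=2\E\times\HH$, and $|v|\sim1$. Expanding the triple products gives $v\times\D=\HH$ and $v\times\B=-\E$, that is,
\[
A^\sharp(v)e=e,\qquad A^\sharp(v):=A(N^{-1},v).
\]
The positive spectral subspace of $A^\sharp(v)$ has dimension two. Let $e,\tilde e$ be an orthonormal basis of it. Choose a unit vector $\vartheta\in\R^3$ satisfying the two linear conditions $\vartheta\cdot v=0$ and $\tilde e\cdot\partial_\vartheta e=0$. Then $\partial_\vartheta e$ is orthogonal to $e$ and $\tilde e$, so
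\[
|\partial_\vartheta e|\le|(1-A^\sharp(v))\partial_\vartheta e|=|A^\sharp(\partial_\vartheta v)e|\lesssim|\nabla^2\omega| .
\]
Differentiating $Ae=\omega e$ gives $A(N,\vartheta)e=(\omega-A(N,\xi))\partial_\vartheta e$. Therefore $|\vartheta\times\E|+|\vartheta\times\HH|\lesssim|\nabla^2\omega|$. The left-hand side is $\gtrsim1$ because $|\E\times\HH|\sim1$.
\end{proof}

\begin{lemma}\label{lem:Int}
For $0<r<\frac12$, $v\in\R^3$ and $j=1,2$,
\[
\int_{|\xi|\sim1}r\kappa+\min\Big(1,\frac{r\kappa}{|v-\nabla\omega_j|}\Big)\,d\xi\lesssim r|\log r|^2 .
\]
\end{lemma}

\begin{proof}
The function $\kappa$ is integrable. For the second term we may, by homogeneity, integrate over a face of a cube, say $\xi_3=1$, $|\xi_1|,|\xi_2|\le1$. We claim that on this face
\begin{equation}\label{eq:Sublevel}
|\{\kappa^{-1}\le d,\ |v-\nabla\omega_j|\le\sigma\}|\lesssim d\sigma .
\end{equation}
By Lemma \ref{lem:Curv} and $(\nabla^2\omega_j)\xi=0$, at almost every point $|\partial_k\partial_l\omega_j|\ge c_0$ for some $k\le2$ and $l\le3$. For fixed $k,l$ this condition is semialgebraic in $(N,\xi)$. So it defines a uniformly bounded number of intervals on each line parallel to the $\xi_k$-axis. On each interval, the set $|\partial_l\omega_j-v_l|\le\sigma$ has length at most $2\sigma/c_0$. As $\{\kappa^{-1}\le d\}$ is covered by two squares of side $O(d)$, Fubini's theorem gives \eqref{eq:Sublevel}.

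Each pair of dyadic values $r\le d,\sigma\lesssim1$ now contributes $O(r)$ to the integral. So do the regions $\kappa^{-1}\le r$, $|v-\nabla\omega_j|\le r$ and $|v-\nabla\omega_j|\ge1$.
\end{proof}

\section{Strichartz estimates in arbitrary media}\label{sec:Str}

\subsection{The dispersive estimate}
Let $N(t,x)$ be block diagonal, symmetric and uniformly elliptic. Denote by $S(t,t')$ the unitary propagator of $\partial_tw+N\CC(\partial)(Nw)=0$, and by $\Pi(N,\xi)$ the orthogonal projection onto the range of $A(N,\xi)$. Fix a real $\beta\in C_c^\infty(\R^3\setminus0)$ with $\beta(D/\lambda)S_\lambda=S_\lambda$. Let $Q(t)$ be the operator with symbol $\beta(\xi/\lambda)\Pi(N(t,x),\xi)$. The components of $Q(t)w(x)$ are of the form $\langle w,g_{t,x}\rangle$, where
\[
g_{t,x}=\beta(D/\lambda)\Pi(N(t,x),D)\,\delta_x\mathbf e
\]
with a coordinate vector $\mathbf e\in\R^6$ and with $N$ frozen at $(t,x)$.

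\begin{proposition}\label{prop:Disp}
Let $\lambda=h^{-2}\geq 1$. Suppose that $N(t,\cdot)$ has Fourier support in $|\xi|\le h^{-1}$, and that $m(t)=\|\partial_{t,x}N(t)\|_{L^\infty}$ satisfies $\int_0^1m\le h$. Then for $\delta>0$ and $v\in\R^3$,
\[
|\langle S(1,0)g_{0,0},g_{1,v}\rangle|\lesssim_\delta h^{-5-3\delta}.
\]
\end{proposition}

\begin{proof}
We may assume that $h$ and $\delta$ are small. Put $r=h^{1-\delta}$ and $N_0=N(0,0)$.

\emph{Decomposition into wave packets.} Take $\varphi\in C_c^\infty$ with $\int\varphi=1$. Then
\[
g_{0,0}=h^{-9/2}\int_{|\eta|\sim1}f_\eta\,d\eta,\qquad f_\eta=h^{3/2}\varphi\Big(\frac{h^2D-\eta}h\Big)g_{0,0}.
\]
Fix $\eta$ off the lines of Lemma \ref{lem:Axes} for $N_0$. Let $w(t)=S(t,0)f_\eta$ and $Y=(h^2D-\eta)/h$. All the norms $\|(x/h)^\alpha Y^{\alpha'}f_\eta\|$ are bounded.

A commutator with $Y$ applies $hD$ to the coefficients of the equation, and $|(hD)^\alpha N|\lesssim hm(t)$ for $\alpha\ne0$. Since $D=h^{-2}(\eta+hY)$, we find
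\[
\frac d{dt}\|Y^\alpha w\|\lesssim\frac{m(t)}h\sum_{|\alpha'|\le|\alpha|}\|Y^{\alpha'}w\| .
\]
Hence $\|Y^\alpha w\|\lesssim_\alpha1$, and the part of $w$ with $|h^2D-\eta|\ge r/4$ is $O(h^\infty)$ in every Sobolev norm. By finite speed of propagation and interpolation, the same is true for the part with $|x|\ge C_0$.

Let $\tilde\varphi\in C_c^\infty$ equal $1$ on the unit ball, and $G=(h^2/r)^{3/2}\tilde\varphi((h^2D-\eta)/r)g_{1,v}$. Then $\|G\|\lesssim1$ and $\|(x-v)G\|\lesssim h$. Consequently, for $c\in\Sy$ and $\|f\|\lesssim1$,
\begin{equation}\label{eq:Cheb}
|\langle\Op(c)f,G\rangle|\lesssim\min\Big(1,\frac{\|(x-V)f\|+h}{|v-V|}\Big).
\end{equation}
With $\kappa=\kappa(\eta)$ and $V_j=\nabla_\xi\omega_j(N_0,\eta)$ we shall prove
\begin{equation}\label{eq:Packet}
|\langle w(1),G\rangle|\lesssim r\kappa+\sum_{j,\pm}\min\Big(1,\frac{r\kappa}{|v\mp V_j|}\Big).
\end{equation}
Given this, Lemma \ref{lem:Int} bounds the quantity in the proposition by $h^{-9/2}(r/h^2)^{3/2}\,r|\log r|^2\lesssim h^{-5-3\delta}$.

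\emph{Reduction to a $2\times2$ system.} Let $\phi\in C_c^\infty(\R^3;\R^3)$ be the identity on the unit ball, and put
\[
\Theta(t,x,\xi)=\Big(N\big(t,C_0\phi(x/C_0)\big),\ \eta+r\phi\big((\xi-\eta)/r\big)\Big),\qquad\Theta_0=(N_0,\eta).
\]
There is $t_0$ with $m(t_0)\le h$, and $|N(t)-N(t_0)|\le h$ for all $t$. Together with Bernstein's inequality this yields
\begin{equation}\label{eq:Theta}
\Theta-\Theta_0\in r\Sy,\qquad\partial_{x,\xi}\Theta\in\Sy,\qquad\partial_{t,x}\Theta\in m(t)\Sy .
\end{equation}
From now on $A,O,a,b,\omega_j$ are composed with $\Theta$. The localization of $w$ gives $\partial_tw+ih^{-2}\Op(A)w=O(h)$ in $L^1L^2$. By \eqref{eq:Block}, \eqref{eq:Theta} and the composition rule, $w_\pm=\Op(O_\pm^t)w$ and $w_0=\Op(O_0^t)w$ satisfy
\[
\partial_tw_\pm\pm ih^{-2}\Op(a)w_\pm=O(h),\qquad\partial_tw_0=O(h)\qquad\text{in }L^1L^2 .
\]
Moreover $w=\sum_\pm\Op(O_\pm)w_\pm+\Op(O_0)w_0+O(h^2)$. The projection $\Pi$ in $f_\eta$ gives $\|w_0(0)\|\lesssim r$, so $w_0$ contributes $O(r)$ to \eqref{eq:Packet}.

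We treat $w_+$; the argument for $w_-$ is the same. Up to $O(h)$ in $L^\infty L^2$, it equals the solution of
\[
\partial_tz+ih^{-2}\Op(a)z=0,\qquad z(0)=w_+(0).
\]
We have $\|xz(0)\|\lesssim h$. The frequency localization of $w$ shows that for $c,c'\in\Sy$,
\begin{equation}\label{eq:Local}
\|\Op(c)\Op(c')z\|\lesssim\gamma'+h\quad\text{if $c$ obeys the bounds of $\gamma'\Sy$ on }|\xi-\eta|\le r .
\end{equation}
Let $\gamma=|b(\Theta_0)|$ and $X_j=x-tV_j$. By Lemma \ref{lem:Axes}, $\nabla_\xi a-V_j$ obeys the bounds of $(r+\kappa\gamma)\Sy$ on $|\xi-\eta|\le r$. So \eqref{eq:Moment} and \eqref{eq:Local} give
\begin{equation}\label{eq:First}
\|X_jz\|_{L^\infty L^2}\lesssim r+\kappa\gamma .
\end{equation}
If $\gamma\le C_1r$, with a large constant $C_1$, then \eqref{eq:Packet} follows from \eqref{eq:Cheb}.

\emph{Separated modes.} Let $\gamma>C_1r$. Then $b/\gamma$ stays close to $b(\Theta_0)/\gamma$, and the unit eigenvectors $e_1,e_2$ of $a$ are smooth functions of $b/\gamma$. By \eqref{eq:Theta} and Lemma \ref{lem:Axes},
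\[
e_j-e_j(\Theta_0)\in\tfrac r\gamma\Sy,\quad\partial_{x,\xi}e_j\in\tfrac1\gamma\Sy,\quad\partial_\xi e_j\in\kappa\Sy,\quad\partial_{t,x}e_j\in\tfrac{m}\gamma\Sy .
\]
From $\partial\omega_j=\partial a_0+e_j^t(\partial b)e_j$ we get $\partial_\xi\omega_j\in\Sy$, $\partial_x\omega_j\in m\Sy$ and $\partial_x\partial_\xi\omega_j\in\frac m\gamma\Sy$. The same formula shows that on $|\xi-\eta|\le r$ the symbol $\nabla_\xi\omega_j-V_j$ obeys the bounds of $(r+\kappa\gamma\cdot r/\gamma)\Sy\subset r\kappa\Sy$.

The composition rule gives for $z_j=\Op(e_j^t)z$ the equation
\[
\partial_tz_j+ih^{-2}\Op(\omega_j)z_j=\Op(c_j)z,\qquad c_j\in\tfrac{m(t)}\gamma\Sy .
\]
Since $\int m/\gamma\le h/\gamma\lesssim1$, we may apply \eqref{eq:Moment}. The right-hand side, which describes mode conversion, is controlled by \eqref{eq:First}. With \eqref{eq:Local} we obtain
\[
\|X_jz_j\|_{L^\infty L^2}\lesssim h+r\kappa+\frac h\gamma(r+\kappa\gamma)\lesssim r\kappa .
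\]
Finally $z=\sum_j\Op(e_j)z_j+O(h^2\kappa/\gamma)$, and the error is $O(r\kappa)$. Now \eqref{eq:Cheb} gives \eqref{eq:Packet}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Str}}
Normalize $\|u(0)\|+\|Pu\|_{L^1L^2}=1$. Differentiating $\langle Mu,u\rangle$ gives $\|u\|_{L^\infty L^2}\lesssim1$.

\emph{Truncation and partition of time.} Let $N$ be the spatial convolution of $M^{1/2}$ with a nonnegative mollifier of scale $\lambda^{-2/3}$ and Fourier support in $|\xi|\le\lambda^{2/3}$. Split $[0,T]$ into $O(\lambda^{1/3})$ intervals $I$ with
\[
|I|+\|\partial_{t,x}(M,N)\|_{L^1_IL^\infty}\le\lambda^{-1/3}.
\]
The function $w=NS_\lambda u$ satisfies
\[
\partial_tw+N\CC(\partial)(Nw)=(\partial_tN)S_\lambda u+NS_\lambda Pu+N\CC(\partial)\big((N^2-M)S_\lambda u+[M,S_\lambda]u\big).
\]
We have $|N^2-M|\lesssim\lambda^{-2/3}\|\nabla M(t)\|_{L^\infty}$ and $\|\nabla[M,S_\lambda]u\|\lesssim\|\nabla M(t)\|_{L^\infty}\|u\|$. So the right-hand side is $O(1)$ in $L^1_IL^2$.

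\emph{The dispersive part.} Let $t',t\in I$ with $\tau=t-t'\ge\lambda^{-1}$, and rescale space and time by $\tau$. The hypotheses of Proposition \ref{prop:Disp} hold with $h=(\lambda\tau)^{-1/2}$, because $\tau\le\lambda^{-1/3}$ implies $\lambda^{2/3}\tau\le h^{-1}$ and $\lambda^{-1/3}\le h$. After renaming $\delta$ we find
\[
\|Q(t)S(t,t')Q(t')^*\|_{L^1\to L^\infty}\lesssim\lambda^{3+\delta}(\lambda|t-t'|)^{-1/2}.
\]
For $|t-t'|\le\lambda^{-1}$ this follows from the Cauchy--Schwarz inequality. The $TT^*$ argument and Duhamel's formula give $\|Qw\|_{L^4_IL^\infty}\lesssim\lambda^{5/4+\delta}$. Summing fourth powers over $I$ gives $\|Qw\|_{L^4_TL^\infty}\lesssim\lambda^{4/3+\delta}$. Interpolating with $\|Qw\|_{L^\infty L^q}\lesssim\lambda^{3(1/2-1/q)}$, we obtain
\[
\|Qw\|_{L^p_TL^q}\lesssim\lambda^{\rho+\frac1{3p}+\delta}.
\]

\emph{The charges.} Write $u_\lambda=S_\lambda u(t)$, and let $N_x=N(t,x)$ be frozen. Then
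\begin{align*}
w(x)-Qw(x)&=\big[\beta(D/\lambda)(1-\Pi(N_x,D))N_xu_\lambda\big](x)\\
&\quad+\big[\beta(D/\lambda)\Pi(N_x,D)(N_x-N)u_\lambda\big](x).
\end{align*}
The kernel of $A(N_x,\xi)$ is spanned by $N_x^{-1}(\xi,0)$ and $N_x^{-1}(0,\xi)$. Hence the first term is an operator of order $-1$ applied to $S_\lambda\rho_{em}$, and its $L^q$ norm is $\lesssim\lambda^{-1}\|S_\lambda\rho_{em}\|_{L^q}$. Since $|\nabla N|\lesssim\lambda^{2/3}$, the second term has $L^q$ norm $\lesssim\lambda^{-1/3}\|u_\lambda\|_{L^q}\lesssim\lambda^\rho$. The proof is complete. \hfill$\Box$

\section{Local well-posedness for quasilinear Maxwell equations}\label{sec:LWP}

We prove Theorem \ref{thm:LWP} along the lines of \cite{IT}.

\emph{A priori estimates.} Let $u$ be a smooth solution with $\|u_0\|_{H^s}\lesssim R$. Suppose that $T\le1$ and $\|\partial_{t,x}u\|_{L^1_TL^\infty}\le1$. Then $\|u\|_{L^\infty}\lesssim R+1$, and $M=M(u)$ satisfies \eqref{eq:Hyp} with $\Lambda=\Lambda(R)$. For $s'>0$ the charge-free field $w=\langle D\rangle^{s'}u$ solves
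\[
Pw=\sum_k\partial_{\xi_k}\CC\,\big((\partial_kM)w+[M,\langle D\rangle^{s'}]\partial_ku\big).
\]
The Kato--Ponce \cite{KP} and Moser estimates give $\|Pw\|\lesssim_R\|\nabla u\|_{L^\infty}\|w\|$. By the energy estimate,
\begin{equation}\label{eq:Tame}
\|u\|_{L^\infty_TH^{s'}}+\|Pw\|_{L^1_TL^2}\lesssim_{R,s'}\|u_0\|_{H^{s'}} .
\end{equation}
Take $s'=s$ and apply Theorem \ref{thm:Str} to $w$. With the equation for $\partial_tu$, this gives
\[
\|\partial_{t,x}u\|_{L^4_TL^\infty}\lesssim_R1+\sum_{\lambda\ge1}\lambda^{1-s}\lambda^{4/3+\delta}\lesssim_R1
\]
for $\delta<s-7/3$. Hence $\|\partial_{t,x}u\|_{L^1_TL^\infty}\le\frac12$ if $T=T(R)$ is small. By a continuity argument and \cite{Kato}, smooth solutions exist on $[0,T]$ and obey these bounds.

\emph{Differences.} The difference of two solutions $u,u'$ solves $P(u-u')=0$ with the coefficient $\int_0^1M(u'+\theta(u-u'))\,d\theta$, which satisfies \eqref{eq:Hyp}. Thus
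\begin{equation}\label{eq:Diff}
\|u-u'\|_{L^\infty_TL^2}\lesssim\|u_0-u_0'\| .
\end{equation}
This applies to all solutions in the class of the theorem, and proves uniqueness.

\emph{Existence and continuity.} Let $u^n$ be the solution with data $S_{\le2^n}u_0$. Put $c_n=\sum_{j\ge0}2^{-|n-j|/2}\|S_{2^j}u_0\|_{H^s}$, with the low frequencies included in the term $j=0$. By \eqref{eq:Tame} and \eqref{eq:Diff},
\[
\|u^n\|_{L^\infty H^{s+1}}\lesssim2^nc_n,\qquad\|u^{n+1}-u^n\|_{L^\infty L^2}\lesssim2^{-ns}c_n .
\]
So $u^n$ converges in $C([0,T];H^s)$ to a solution $u$ with $\nabla u\in L^4_TL^\infty$, and $\|u-u^n\|^2_{L^\infty H^s}\lesssim\sum_{j\ge n}c_j^2$. This tail tends to zero uniformly on compact sets of data. Each map $u_0\mapsto u^n$ is continuous into $C([0,T];H^s)$, by interpolation between \eqref{eq:Tame} and \eqref{eq:Diff}. Hence so is $u_0\mapsto u$. \hfill$\Box$

\section{Sharpness and norm inflation}\label{sec:Counter}

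The solution in Theorem \ref{thm:Ill} consists of three waves. The first forms a guide. The second is trapped by the guide, and has a gradient of size one at a moving point although its $H^s$ norm is small. The third travels with this point, and its frequency is amplified.

\subsection{The crystal}
Let $W$ be given by \eqref{eq:W}; cutting off the cubic terms gives an admissible extension. We have $M(u)=M_0+M_1(u)$, where $M_1(u)$ acts on the components $\D'=(\D_1,\D_2)$ by the matrix
\[
\begin{pmatrix}10u_1&2u_2\\2u_2&2u_1\end{pmatrix}.
\]
The system is invariant under the reflection $x_2\mapsto-x_2$, combined with a change of sign of $\D_2,\B_1,\B_3$. Invariant fields are called \emph{symmetric}.

Let $c=\frac25$, $\xi=(k,1)$ with $k\in\R^2$, and $k_\pm=k\pm(1,0)$. Let $J$ be the rotation by $\pi/2$. An eigenvector of $\CC(\xi)M(u)$ with eigenvalue $\omega\ne0$ is transversal, that is, $\xi\cdot\D=\xi\cdot\B=0$. Eliminating $\D_3$ and $\B_3$ gives $\omega\B'=J(1+ck_+\otimes k_++M_1)\D'$ and $\omega\D'=-J(1+ck_-\otimes k_-)\B'$. So $\omega_1^2,\omega_2^2$ are the eigenvalues of
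\begin{equation}\label{eq:Red}
(1+cJk_-\otimes Jk_-)\big(1+ck_+\otimes k_++M_1(u)\big).
\end{equation}
For $u=0$ the numbers $\omega_j^2-1$ have product $c^2(|k|^2-1)^2$ and sum $2c(|k|^2+1)+4c^2k_2^2$. Therefore $\omega_2>\xi_3$ and $\omega_1\ge\xi_3$, with equality exactly on the cone over Hamilton's circle,
\[
\Gamma=\{\xi_3=(\xi_1^2+\xi_2^2)^{1/2}>0\}.
\]
Near $\Gamma$ we have $\omega_1-\xi_3=\q^2$, where $\q$ is smooth and homogeneous of degree $\frac12$, and
\[
\nabla\q(k,1)=(5+2k_2^2)^{-1/2}(k_1,k_2,-1)\qquad\text{for }|k|=1 .
\]

Write such $k$ as $(\zeta_2^2-\zeta_1^2,-2\zeta_1\zeta_2)$ with a unit vector $\zeta\in\R^2$. The eigenvector for $\omega_1=1$ is $\iota\zeta=(\zeta_1,\zeta_2,\zeta_1,-\zeta_2,\zeta_1,\zeta_2)$. The derivative of $\omega_1$ at $u=0$ in the direction $u$ is
\[
\omega_1'[u]=\frac{\langle M_1(u)\iota\zeta,\iota\zeta\rangle}{\langle M_0\iota\zeta,\iota\zeta\rangle}=(3-2k_1)u_1-k_2u_2 .
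\]
The profile of the guide is the symmetric quadratic polynomial
\[
\Psi(y)=\iota\big(y_2^2+y_3^2+(y_1-y_3)^2,\,-2y_2y_3\big).
\]
For $|k|=1$ we have $\Psi(k_1,k_2,-1)=\iota(3+2k_1,2k_2)$ and $9-4k_1^2-2k_2^2=5+2k_2^2$. By homogeneity,
\begin{equation}\label{eq:Flat}
\omega_1'[\Psi(\nabla\q(\xi))]=1\qquad\text{for all }\xi\in\Gamma .
\end{equation}
This identity makes the oscillator frequency in the guide the same at every point of $\Gamma$. The constants in \eqref{eq:W} were chosen to achieve it.

We also need that
\begin{equation}\label{eq:Span}
\Psi\in\operatorname{span}\{(\xi\cdot y)^2\,\iota\zeta:\ \xi=(k,1)\in\Gamma\}.
\end{equation}
Indeed, this span contains the coefficients $P_j$ of
\[
\big(y_3-y_1-2\tau y_2+\tau^2(y_3+y_1)\big)^2\iota(1,\tau)=\sum_j\tau^jP_j(y),
\]
and $4\Psi=5P_0+P_2+P_4$.

From now on we use the moving coordinates $y=(x_1,x_2,x_3-t)$. For small fields \eqref{eq:QL} reads
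\[
\NN(u):=\partial_tu+Lu+\tfrac12\CC(\partial)(M_1(u)u)=0,\qquad L=\CC(\partial)M_0-\partial_3 .
\]
The matrix $L(\xi)=\CC(\xi)M_0-\xi_3$ is self-adjoint for the inner product given by $M_0$. On transversal vectors its eigenvalues are $\pm\omega_j-\xi_3$. Hence, for such vectors $f$,
\begin{equation}\label{eq:Coercive}
|L(\xi)f|\gtrsim|\xi|\,d(\xi)^2|f|,\qquad d(\xi)=\dist(\xi/|\xi|,\Gamma\cup-\Gamma).
\end{equation}

\subsection{Guided waves and the proof of Theorem \ref{thm:Sharp}}
Fix $0<\sigma<\frac13$ and then a small $\delta>0$. For $\lambda\to\infty$ set
\[
\Omega=\lambda^\sigma,\quad\theta=(\Omega/\lambda)^{1/2},\quad\nu=\lambda^{1-\delta}\theta,\quad\alpha=\Omega^2/\nu=\lambda^\delta\Omega\theta,\quad\n=\lambda^{-9/4}\Omega^{-1/4}.
\]
Since $\Omega\theta=\lambda^{(3\sigma-1)/2}$, the number $\alpha$ is a negative power of $\lambda$.

Let $e(\xi)$ be a smooth real eigenvector of $\CC(\xi)M_0$ for $\omega_1$, in a small neighbourhood of a point of $\Gamma$ with $\xi_2\ne0$. Put $B(\xi)=\CC(\xi)M_1(\Psi(\nabla\q))$. The vector $Be$ is transversal. On $\Gamma$ its spectral component along $e$ is $e$, by \eqref{eq:Flat}. Inverting $L(\xi)$ on the other three transversal eigenspaces, we find a smooth transversal $\tilde e(\xi)$ with
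\[
Be=e+L(\xi)\tilde e+O(\q).
\]
For a complex amplitude $a\in C_c^\infty$ supported in this neighbourhood, and $g(p)=e^{-p^2/2}$, define the charge-free field
\[
U_1=\re\frac{e^{-i\Omega t}}{\lambda\theta}\int e^{i\lambda\xi\cdot y}a(\xi)\big[g(\q/\theta)e(\xi)+\theta^2g''(\q/\theta)\tilde e(\xi)\big]\,d\xi .
\]

\begin{lemma}\label{lem:Guided}
With $Z=(\Omega^{-1}\partial_t,\lambda^{-1}\nabla_y)$ we have for all $\gamma$ and $n$, uniformly in $t$,
\begin{gather}
\|\langle\lambda\theta y\rangle^nZ^\gamma U_1\|\lesssim\n,\qquad|Z^\gamma U_1|\lesssim\lambda^{-1}\langle\lambda y\rangle^{-1/2},\label{eq:U1a}\\
\big\|Z^\gamma\big(\partial_tU_1+LU_1+\Omega^2\CC(\partial)(M_1(\Psi)U_1)\big)\big\|\lesssim\Omega\theta\,\n .\label{eq:U1b}
\end{gather}
Moreover $\lambda U_1(t,Y/\lambda)=\re(e^{-i\Omega t}F(Y))+o(1)$ locally uniformly in $Y$, where
\[
F(Y)=\sqrt{2\pi}\int_\Gamma e^{i\xi\cdot Y}a(\xi)e(\xi)\,\frac{dS}{|\nabla\q|}.
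\]
\end{lemma}

\begin{proof}
The first bound follows from Plancherel's theorem, as $\lambda^{-5/2}\theta^{-1/2}=\n$. For the second bound and for the limit, integrate first over the level sets of $\q$. These have a nonvanishing principal curvature.

Put $p=\q/\theta$. Multiplication by $y$ acts on the integrand as $i\lambda^{-1}\nabla_\xi$, and $\Omega^2\lambda^{-2}\theta^{-2}=\theta^2$. So the operator in \eqref{eq:U1b} replaces $a[\dots]$ by
\[
i\Omega a\big[(p^2-1)g\,e+g''(L(\xi)\tilde e-Be)\big]+O(\Omega\theta e^{-p^2/4}).
\]
Since $g''=(p^2-1)g$, the whole expression is $O(\Omega\theta e^{-p^2/4})$.
\end{proof}

We replace $U_1$ by the average of itself and its mirror image. This preserves \eqref{eq:U1a}, \eqref{eq:U1b} and the values of $\D_1$ on $y_2=0$.

\begin{proof}[Proof of Theorem \ref{thm:Sharp}]
Let $M=M_0+\chi(\nu y)\Omega^2M_1(\Psi(y))$, where $\chi\in C_c^\infty$ equals $1$ near $0$. Then $\|M-M_0\|_{W^{1,\infty}}\lesssim\alpha\to0$. Lemma \ref{lem:Guided} gives $\|U_1(0)\|+\|PU_1\|_{L^1L^2}\lesssim\n$. If the first component of $F(0)$ is nonzero, then $\|U_1\|_{L^1L^\infty}\gtrsim\lambda^{-1}=\lambda^{(5+\sigma)/4}\n$. The field $U_1$ has $O(1)$ dyadic pieces, and $\sigma$ can be taken arbitrarily close to $\frac13$.
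\end{proof}

\subsection{Stability of approximate solutions}
Given parameters $1\le\Omega_*\le\lambda_*$, let $Z=(\Omega_*^{-1}\partial_t,\lambda_*^{-1}\nabla_y)$ and
\[
\nm u_k=\lambda_*^{9/4}\Omega_*^{1/4}\sum_{|\gamma|\le k}\|Z^\gamma u\|_{L^\infty L^2},\qquad|u|_k=\lambda_*\sum_{|\gamma|\le k}\|Z^\gamma u\|_{L^\infty L^\infty}.
\]
We have $\int(1+|\xi|d^2/\Omega_*)^{-2}\langle\xi/\lambda_*\rangle^{-4}d\xi\lesssim\lambda_*^{5/2}\Omega_*^{1/2}$. By \eqref{eq:Coercive} and the Cauchy--Schwarz inequality, charge-free fields therefore satisfy
\begin{equation}\label{eq:Emb}
|u|_k\lesssim\nm u_{k+2}+\Omega_*^{-1}\nm{Lu}_{k+2}.
\end{equation}

\begin{lemma}\label{lem:Stab}
Fix $k\ge7$ and $t_0<t_1<1$. Let $V\in C^\infty([t_0,1];H^\infty)$ be charge-free and sufficiently small in $L^\infty$. Suppose that, as $\lambda_*\to\infty$,
\[
|V|_0\lesssim\Omega_*,\qquad|ZV|_k\lesssim1,\qquad\eta:=\nm{\NN(V)}_k\to0 .
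\]
Then for large $\lambda_*$ there is a smooth charge-free solution of $\NN(U)=0$ on $[t_1,1]$ with $\nm{U-V}_k+|U-V|_{k-3}\lesssim\eta$. It is symmetric if $V$ is.
\end{lemma}

\begin{proof}
Let $\chi(t)$ vanish near $t_0$ and equal $1$ on $[t_1,1]$. Put $U=V+w$, where
\begin{equation}\label{eq:Err}
\partial_tw+Lw+\CC(\partial)\big(M_1(V)w+\tfrac12M_1(w)w\big)=-\chi\NN(V),\qquad w(t_0)=0 .
\end{equation}
Then $w$ is charge-free, and all its derivatives vanish at $t_0$. We work on an interval where $|w|_{k-3}\le1$.

Apply $Z^\gamma$ with $|\gamma|\le k$. The principal part is the linear Maxwell operator with coefficient $M(U)$, or $M(V+w/2)$ if $\gamma=0$. This coefficient is uniformly Lipschitz. The other terms have one of the forms
\[
\lambda_*Z^{\gamma'}V\,Z^{\gamma''}w\quad(\gamma'\ne0),\qquad\lambda_*Z^{\gamma'}w\,Z^{\gamma''}w,
\]
with $|\gamma'|+|\gamma''|\le k+1$ and at most $k$ derivatives on each $w$. In the second form one factor carries at most $k-3$ derivatives. The energy estimate thus gives $\nm w_k\lesssim\eta$.

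Solving \eqref{eq:Err} for $Lw$ gives $\nm{Lw}_{k-1}\lesssim\Omega_*\eta$. By \eqref{eq:Emb}, $|w|_{k-3}\lesssim\eta$. A continuity argument completes the proof.
\end{proof}

\subsection{The guide as a solution of the nonlinear equation}

\begin{proposition}\label{prop:Guide}
For large $\lambda$ there is a smooth, symmetric, charge-free solution of $\NN(U_0)=0$ on $[-2,1]$ such that, with $(\Omega_*,\lambda_*)=(1,\nu)$, we have $\nm{U_0}_8+|U_0|_8\lesssim\alpha$ and
\[
|Z^\gamma(U_0-\Omega^2\Psi)|\lesssim\alpha\nu^{-3/2}\qquad\text{for }|\gamma|\le8,\ |\nu y|\le\lambda^{-\delta/2}.
\]
\end{proposition}

\begin{proof}
Call a family of real charge-free fields on $[-3,1]$ \emph{bounded} if $\nm u_k+\nm{Lu}_k\lesssim_k1$ for all $k$. By \eqref{eq:Emb} we then have $|u|_k\lesssim_k1$.

Fix a large $n$. Let $\mathcal Tu(t)$ be the Taylor polynomial of degree $n$ of $Y\mapsto\nu u(t,Y/\nu)$ at $0$. Let $\mathcal P$ be the complex span of the polynomials $(\xi\cdot Y)^je$ with $j\le n$, $\xi\in\Gamma$ and $e\in\ker L(\xi)$. This space is invariant under conjugation, and contains $\Psi$ by \eqref{eq:Span}. We need two facts, in which the errors are measured in every $C^k([-3,1])$.

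(a) \emph{If $u$ is bounded, then $\mathcal Tu$ is within $O(\nu^{-1/2})$ of its projection to $\mathcal P$.}

Let $\xi_*$ be a point of $\Gamma\cup-\Gamma$ nearest to $\xi$. By the spectral decomposition of $L(\xi)$, the distance from $\hat u(\xi)$ to $\ker L(\xi_*)$ is $\lesssim d|\hat u|+|\xi|^{-1}|L(\xi)\hat u|$. Also $|\xi-\xi_*|\le d|\xi|$. By Fourier inversion, \eqref{eq:Coercive} and the Cauchy--Schwarz inequality,
\[
\dist(\mathcal Tu,\mathcal P)\lesssim\nu^{1-9/4}\Big(\int\Big[\frac{d^2}{(1+|\xi|d^2)^2}+\frac1{|\xi|^2}\Big]\langle\xi/\nu\rangle^{-4}d\xi\Big)^{1/2}\lesssim\nu^{-1/2}.
\]
The same argument applies to $\partial_t^ku$.

(b) \emph{If $\pi(t)\in\mathcal P$ is real and bounded in every $C^k$, then there is a bounded solution of $(\partial_t+L)u=0$ with $\mathcal Tu=\pi+O(\nu^{-1/2})$.}

We may assume $\pi=\phi(t)\pi_0$ with $\phi$ and $\pi_0$ real. Extending $\phi$ to a Schwartz function, we write $\phi(t)=\re\int e^{-itp^2}f(p)\,dp$, with $f$ bounded, rapidly decreasing and supported in $p\ge0$. As $\mathcal P$ has finite dimension, $\pi_0$ is the Taylor polynomial of $\int_\Gamma e^{i\xi\cdot Y}e_0(\xi)\,dS/|\nabla\q|$ for some smooth, compactly supported section $e_0$ of the complex eigenline of $\omega_1$. Take
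\[
u=\re\,\nu^{-1/2}\int e^{i\nu(\xi\cdot y-t\q^2)}f(\nu^{1/2}\q)\,e_0(\xi)\,d\xi .
\]
It is bounded by Plancherel's theorem. The substitution $p=\nu^{1/2}\q$ gives the assertion about $\mathcal Tu$.

\smallskip

By (b) there is a bounded free wave $u_1$ with $\mathcal Tu_1=\Psi+O(\nu^{-1/2})$. Let $\chi(t)$ vanish near $-3$ and equal $1$ on $[-\frac52,1]$. For $j\ge2$ solve inductively
\[
(\partial_t+L)u_j=-\tfrac12\chi\sum_{0<i<j}\CC(\partial)(M_1(u_i)u_{j-i})
\]
with zero data at $t=-3$. The right-hand side is $O(1)$ in every $\nm\cdot_k$, so $u_j$ is bounded. By (a) and (b) we can subtract a bounded free wave from $u_j$ so that $\mathcal Tu_j=O(\nu^{-1/2})$. At each step we average with the mirror image to make $u_j$ symmetric.

On $[-\frac52,1]$ the sum $V=\sum_{j\le j_0}\alpha^ju_j$ satisfies $\nm{\NN(V)}_k\lesssim\alpha^{j_0+1}\le\alpha\nu^{-1/2}$ for a large fixed $j_0$. Lemma \ref{lem:Stab} with $k=n+20$ yields $U_0$. Since $\alpha\nu^{-1}\Psi(\nu y)=\Omega^2\Psi(y)$, Taylor's formula gives
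\[
|Z^\gamma(U_0-\Omega^2\Psi)|\lesssim\alpha\nu^{-1}\big(\nu^{-1/2}+|\nu y|^{n-7}\big)\qquad\text{for }|\gamma|\le 8,\ |\nu y|\le1 .
\]
It remains to choose $n$ large in terms of $\delta$.
\end{proof}

We now superpose the two waves. We take $\sigma=(\sqrt{185}-13)/2<\frac13$, for which
\begin{equation}\label{eq:sstar}
\frac94+\frac\sigma4=\frac{13}4-\frac{4\sigma}{1+\sigma}=s_* .
\end{equation}

\begin{proposition}\label{prop:Back}
Let $0\le s<s_*$, let $\delta$ be small, and fix the amplitude $a$. For large $\lambda$ there is a smooth, symmetric, charge-free solution $U=(\D,\B)$ on $[-1,1]$ such that
\[
\|U\|_{L^\infty H^s}+\|U\|_{L^\infty}\to0,\qquad\|\nabla U\|_{L^\infty}\lesssim1,
\]
and $\lambda\D_1(t,Y/\lambda)=\re(e^{-i\Omega t}F_1(Y))+o(1)$, uniformly in $t$ and locally uniformly on $Y_2=0$.
\end{proposition}

\begin{proof}
The residual $\NN(U_0+U_1)$ is the sum of the expression in \eqref{eq:U1b} and
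\[
\CC(\partial)\big(M_1(U_0-\Omega^2\Psi)U_1\big)+\tfrac12\CC(\partial)\big(M_1(U_1)U_1\big).
\]
We estimate these two terms in $L^2$, with up to seven derivatives $\Omega^{-1}\partial_t$ or $\lambda^{-1}\nabla$. For the first, the region $|\nu y|\ge\lambda^{-\delta/2}$ is negligible by \eqref{eq:U1a}. Proposition \ref{prop:Guide} then gives the bound $\lambda\alpha\nu^{-3/2}\n=\lambda^{2\delta}\alpha^{1/2}\n$. For the second, we use \eqref{eq:U1a} separately on $|\lambda y|\le\theta^{-1/4}$ and on its complement. Both give $\theta^{1/8}\n$.

Apply Lemma \ref{lem:Stab} to $V=U_0+U_1$ with $k=7$ and $(\Omega_*,\lambda_*)=(\lambda^{2\delta}\Omega,\lambda)$. The hypotheses on $V$ hold because $\lambda\alpha/\nu=\Omega_*$. For small $\delta$,
\[
\eta\lesssim\lambda^{\delta/2}\big(\Omega\theta+\lambda^{2\delta}\alpha^{1/2}+\theta^{1/8}\big)\to0 .
\]
We obtain $U$ with $|U-V|_4\to0$. Moreover $\lambda U_0(t,Y/\lambda)=\lambda^{-1}\Omega^2\Psi(Y)+O(\lambda^{2\delta}\alpha^{1/2})\to0$. This proves the pointwise assertions. Finally,
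\[
\|U\|_{L^\infty H^s}\lesssim\Omega^2\nu^{s-13/4}+\lambda^{s-9/4}\Omega^{-1/4},
\]
which tends to zero for small $\delta$ by \eqref{eq:sstar}.
\end{proof}

As $a$ varies, the functions $F_1|_{Y_2=0}$ are dense in the continuous functions on any compact set. Indeed, $(\xi_1,\xi_3)$ are coordinates on our piece of $\Gamma$, and the first component of $e$ does not vanish there. So the Fourier transform of an annihilating measure vanishes on an open set, and the measure is zero.

\subsection{A ray with growing frequency}
By symmetry, the Hamilton flow of $\omega_1$ for the medium $M(U)$ preserves $\{x_2=\xi_2=0\}$. On this set the matrix \eqref{eq:Red} is diagonal. Near the direction $(1,0,1)$ we read off
\[
\omega_1^2=(1+2\D_1)\big(\xi_3^2+c(\xi_1-\xi_3)^2\big).
\]
In the coordinates $X=(x_1/\sqrt c,\,x_1+x_3)$, with dual variable $\Xi$, this says $\omega_1=\mathfrak c|\Xi|$ with $\mathfrak c^2=1+2\D_1$. Put $r=\lambda X_1$, $z=\lambda(X_2-t)$ and $\V(t,r,z)=\lambda\D_1$. Then $(r,z)$ are fixed linear coordinates on the plane $Y_2=0$. The function $\V$ oscillates rapidly in time, and we use Fermat's principle to find a ray that follows its crests.

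\begin{lemma}\label{lem:Ray}
For every $K\ge2$ the amplitude $a$ can be chosen so that, for large $\lambda$, there is a bicharacteristic of $\omega_1$ on $[0,1]$ with $\Xi(0)=(0,1)$, $\Xi(t)/|\Xi(t)|=(0,1)+o(1)$ and $|\Xi(1)|\ge K/2$.
\end{lemma}

\begin{proof}
Let $m(z)$ be smooth and nonincreasing, with $m=2K$ for $z\le0$ and $m=2$ for $z\ge1$. Let $0\le\chi\le1$ be smooth, supported in $[-4,4]$, and equal to $1$ on $[-\pi,\pi]$. We shall choose $\delta_0\le\frac14$ and $R>4$ depending only on $K$. By density and Proposition \ref{prop:Back}, we can then pick $a$ such that for large $\lambda$
\begin{equation}\label{eq:V}
|\V-m(z)\chi(r)\cos(r-\Omega t)|\le\delta_0
\end{equation}
on a fixed neighbourhood of the box $\{|r|\le R,\ |z|\le2K+2\}$. We cut off the difference in \eqref{eq:V} away from the box. Then \eqref{eq:V} holds everywhere, and $\nabla_X\mathfrak c$ remains bounded uniformly in $\lambda$. It suffices to find the ray for the modified speed and to show that it stays in the box.

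\emph{A control problem.} Call a curve causal if $|\dot X|\le\mathfrak c$. Equivalently,
\begin{equation}\label{eq:Causal}
\dot z+\frac{\dot r^2+\dot z^2}{2\lambda}\le\V .
\end{equation}
Let $\Phi(r,z)$ be the minimum of $z(0)$ over causal curves that end at $(r,z)$ at time $1$. This is a Mayer problem for $\dot X=\mathfrak cv$ with controls $|v|\le1$. The minimum is attained and $\Phi$ is locally Lipschitz (cf.\ \cite[Chapter~7]{CS}).

Along a minimizer solve $\dot\Xi=-(v\cdot\Xi)\nabla\mathfrak c$ with $\Xi(0)=(0,1)$. First variations satisfy
\[
\delta X_2(0)=\Xi(1)\cdot\delta X(1)-\int_0^1\mathfrak c\,\Xi\cdot\delta v\,dt .
\]
Hence $v=\Xi/|\Xi|$, so that $(X,\Xi)$ is a bicharacteristic. Moreover $\nabla\Phi=\Xi(1)$ wherever $\Phi$ is differentiable.

\emph{Following the crests.} Consider a time interval of length $\Delta$ and a value $r_0\in[-4,4]$. There is a path $r(t)$ that starts and ends at $r_0$, has $|\dot r|\le\lambda^{1/2}$, and satisfies
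\[
r\in[-\pi,\pi],\qquad r\equiv\Omega t\mod2\pi
\]
outside a set of times of measure $O(\lambda^{-1/2}(1+\Omega\Delta))$. Recall that $\Omega\ll\lambda^{1/2}$. So for large $\lambda$ we obtain a causal curve by setting $\dot z=m(z)-2\delta_0$ at the good times and $\dot z=-2K-2$ at the others.

On the other hand, all causal curves have $\dot z\le m(z)+\delta_0$. Let $\Phi_0$ be the inverse of the time-one map of $\dot z=m(z)$. By Gronwall's inequality, $|\Phi(r,z)-\Phi_0(z)|\le\frac14$ for $|r|\le4$, if $\delta_0$ is small and $\lambda$ is large. The time-one map sends $[-K,0]$ onto an interval $I\subset[1,3]$ of length $1$. So there is a point of differentiability in $[-4,4]\times I$ with $\partial_z\Phi\ge K/2$. A minimizer ending there has $|\Xi(1)|\ge K/2$.

\emph{Confinement.} This minimizer has $z(0)\le1\le z(1)$ and $\dot z\le2K+1$. Hence $|z|\le2K+2$. Integrating \eqref{eq:Causal} gives $\int|\dot X-(0,1)|^2dt\lesssim_K\lambda^{-1}$. Since $\Xi/|\Xi|$ is uniformly Lipschitz, it equals $(0,1)+o(1)$.

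Suppose that $|r|>R$ at some time. Let $t_1<t_2$ be the endpoints of the component of $\{|r|>4\}$ containing that time, and $\Delta=t_2-t_1$. There $\V\le\frac14$, so \eqref{eq:Causal} gives
\[
z(t_2)-z(t_1)\le\frac\Delta4-\frac{(R-4)^2}{2\lambda\Delta}\le\frac\Delta2-\frac{R-4}{\sqrt{2\lambda}} .
\]
The curve that follows the crests, with $r_0=r(t_2)=\pm4$, increases $z$ by at least $\Delta/2-C_K\lambda^{-1/2}$. Choose $R>4+2C_K$. If we let this curve end at $(r(t_2),z(t_2))$, it starts strictly below $z(t_1)$.

If $t_1=0$, this contradicts minimality. Otherwise $r(t_1)=r_0$, and we continue backwards with the original $r(t)$ and with
\[
\dot z=(\lambda^2+2\lambda\V-\dot r^2)^{1/2}-\lambda .
\]
The minimizer solves the same equation, which is Lipschitz in $z$ because $\dot r=o(\lambda)$. The two solutions cannot cross, so we again obtain a smaller value of $z(0)$. Hence $|r|\le R$ throughout.
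\end{proof}

\subsection{Proof of Theorem \ref{thm:Ill}}
Given $K$, choose $a$ and then $\lambda$ so that Lemma \ref{lem:Ray} applies and $\|U\|_{L^\infty H^s}\le1/K$. Now fix $U$ and the ray $(x(t),\xi(t))$, and extend the ray slightly to negative times. The eigenvalue $\omega_1$ is simple along it. Let $P$ be the linear Maxwell operator with coefficient $M(U)$.

We use Gaussian beams (cf.\ \cite{Ralston}) with a new frequency $\lambda'\to\infty$. For every $n$ there is a finite sum $b=e^{i\lambda'\varphi}\sum_j\lambda'^{-j}b_j$, supported in a thin tube around the ray, such that
\[
\operatorname{Im}\varphi\sim|x-x(t)|^2,\qquad\nabla\varphi(t,x(t))=\xi(t),\qquad Pb=O(\lambda'^{-n})\text{ in }C^n,
\]
and $b_0(t,x(t))$ is a nonzero eigenvector for $\omega_1$. The charges of $b$ are constant in time up to $O(\lambda'^{-n})$, while the support of $b$ moves. So they are $O(\lambda'^{-n})$, and we remove them by the Helmholtz projection. Normalize $\|b(0)\|=K^{-1}\lambda'^{-s}$. Then, with constants depending on $U$,
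\[
\|\partial^\gamma b\|\lesssim\lambda'^{|\gamma|-s},\qquad|\partial^\gamma b|\lesssim\lambda'^{|\gamma|+3/4-s}.
\]

For charge-free solutions of $Pb=0$ the wave action $\langle\CC(D)^{-1}b,b\rangle$ is conserved, because its derivative is $2\re\langle-iMb,b\rangle=0$. For the beam it is conserved up to a negligible error, and it equals $(1+o(1))\langle Mb,b\rangle/(\lambda'\omega_1)$ with $\omega_1\sim|\xi(t)|$. Thus $\|b(1)\|\gtrsim\|b(0)\|$. Since $b(t)$ concentrates at the frequency $\lambda'\xi(t)$, we have for large $\lambda'$, with constants independent of $K$ and $U$,
\[
\|\re b(0)\|_{H^s}\lesssim K^{-1},\qquad\|\re b(1)\|_{H^s}\gtrsim K^{s-1}.
\]

Apply Lemma \ref{lem:Stab} to $V=U+\re b$ with $\Omega_*=\lambda_*=\lambda'$. The residual is quadratic in $b$ up to a negligible term, so
\[
\nm{\NN(V)}_7\lesssim\lambda'^{5/2}\cdot\lambda'^{7/4-s}\cdot\lambda'^{-s}=\lambda'^{17/4-2s}\to0
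\]
for $s>17/8$. We obtain a smooth solution $u$ on $[0,1]$ with $\|u-V\|_{L^\infty H^s}\to0$. For large $\lambda'$ it satisfies $\|u(0)\|_{H^s}\lesssim K^{-1}$ and $\|u(1)\|_{H^s}\gtrsim K^{s-1}$. For $K$ large in terms of $\tau$, the solution $u(t/\tau,x/\tau)$ has the required properties. \hfill$\Box$

\end{document}
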